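\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Torsion subgroups and laws in groups with conical bicombings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hou, Izeki, Ji, Karlsson and Wu recently answered a question of Swenson by
showing that torsion subgroups of CAT(0) groups are finite. We prove the same
for every group acting geometrically on a space with an equivariant conical
bicombing. The main step is a law of large numbers for words in random walks,
which holds in all finite-dimensional spaces with convex distance functions.
\end{abstract}

\section{Introduction}

Let $(X,d)$ be a metric space. A \emph{conical bicombing} on $X$ assigns to each
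pair of points $x,y$ a constant speed geodesic $\sigma(x,y,\cdot):[0,1]\to X$
from $x$ to $y$, in such a way that $\sigma(x,y,t)=\sigma(y,x,1-t)$ and
\[
d(\sigma(x,y,t),\sigma(x',y',t))\leq(1-t)d(x,x')+t\,d(y,y').
\]
It is \emph{equivariant} for a group $\Gamma$ acting on $X$ if
$\gamma\sigma(x,y,t)=\sigma(\gamma x,\gamma y,t)$ for all $\gamma\in\Gamma$.
All actions are by isometries. An action is \emph{proper} if the sets
$\{\gamma:d(x,\gamma x)\leq r\}$ are finite, and \emph{geometric} if in addition
it is cocompact and the closed balls of $X$ are compact.

This weak form of nonpositive curvature was developed by Descombes and Lang
\cite{DL15,DL16}. It is shared by CAT(0) spaces, normed spaces and injective
spaces, and it passes to products. Among the groups acting geometrically on a
space with an equivariant conical bicombing are the CAT(0) groups, the hyperbolic
groups \cite{L13}, the Helly groups \cite{CCGHO25}, and the groups acting
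geometrically on Haettel's CUB spaces \cite{Ha22}.

In the 1990s Swenson asked whether a CAT(0) group can contain an infinite torsion
subgroup, see \cite{Sw99}. Haettel and Osajda \cite{HO21} placed this question
within a general conjecture about nonpositively curved complexes, which they
proved for several classes, including Helly complexes. The original question was
answered only this year:

\begin{thm}\label{thm:cat}
{\rm(\cite[Theorem 1.1]{HIJKW26})} If a group acts geometrically on a
{\rm CAT(0)} space, then all its torsion subgroups are finite.
\end{thm}

The proof depends on the uniform convexity of CAT(0) spaces, which forces a path
of nearly minimal length to stay close to the geodesic between its endpoints.
This fails for bicombings, already in the plane with the $\ell^{1}$-norm. We show
that the answer to Swenson's question is nevertheless the same:

\begin{thm}\label{thm:torsion}
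Let $\Gamma$ act geometrically on a metric space with a $\Gamma$-equivariant
conical bicombing. Then every torsion subgroup of $\Gamma$ is finite.
\end{thm}

The main step is a statement about random products of isometries, which needs
much less. Following Takahashi \cite{T70}, and adding continuity, we call $X$
\emph{convex} if there is a continuous map $\sigma:X\times X\times[0,1]\to X$
such that
\begin{equation}\label{eq:convex}
d(z,\sigma(x,y,t))\leq(1-t)d(z,x)+t\,d(z,y)
\end{equation}
for all $x,y,z$ and $t$. Every conical bicombing is such a map. We say that $X$
has \emph{finite macroscopic dimension} if, for some $\rho$ and $D$, it has an
open cover by sets of diameter at most $\rho$ in which every point lies in at
most $D$ sets. This holds if $X$ has finite covering dimension, and also if $X$
admits a proper cobounded action.

Let a countable group $G$ act on $X$ and fix $o\in X$. Let $\mu$ be a probability
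measure on $G$ of finite first moment, that is,
$\sum_{g}\mu(g)d(o,go)<\infty$. Write $Z_{n}=s_{1}s_{2}\cdots s_{n}$, where the
$s_{i}$ are independent with distribution $\mu$. By Kingman's theorem
\cite{Ki68}, $d(o,Z_{n}o)/n$ converges almost surely and in $L^{1}$ to a constant
$\ell\geq0$, the \emph{drift}.

\begin{thm}\label{thm:words}
Suppose that $X$ is convex and has finite macroscopic dimension, and that $\mu$
is symmetric. Let $w$ be a nontrivial reduced word of length $|w|$ in $r$ letters
and their inverses. Put $W_{n}=w(Z_{n}^{1},\dots,Z_{n}^{r})$, where
$Z^{1},\dots,Z^{r}$ are independent copies of the random walk. Then
\[
\lim_{K\to\infty}\frac{1}{K}\sum_{k=1}^{K}
\mathbb{E}\left|\frac{d(o,W_{2^{k}}o)}{2^{k}}-|w|\,\ell\right|=0.
\]
In particular, if $G$ satisfies a nontrivial law, then $\ell=0$.
\end{thm}

Thus at most dyadic scales the letters of $w$ do not cancel to first order. Here
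$X$ need not be complete or locally compact, the action need not be proper, and
$\sigma$ need not be equivariant. Kesten's criterion for amenability now gives:

\begin{cor}\label{cor:law}
Let $\Gamma$ act properly and coboundedly on a convex metric space. Then every
subgroup of $\Gamma$ that satisfies a nontrivial law is amenable.
\end{cor}

For example, such a group contains no free Burnside group of rank at least two
and large odd exponent, since these are non-amenable \cite{Ad82}.

\medskip
\textbf{Method of proof:}

From \cite{HIJKW26} we take the plan of showing that bounded exponent forces zero
drift. We also take from there the device of cutting $Z_{n}$ into two halves, so
that any two consecutive pieces of a power of $Z_{n}$ again form a random walk.
Schillewaert \cite{S26} used this device to show that
$d(o,Z_{n}^{2}o)/n\to2\ell$ in CAT(0) spaces, which is the closest predecessor of
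Theorem \ref{thm:words}.

We do not try to show that the walk follows a geodesic, as it does in uniformly
convex spaces of nonpositive curvature \cite{KM99}. In the spirit of the
horofunction ergodic theorem of Karlsson and Ledrappier \cite{KL06}, we look
instead at the distance functions that vary at the full rate $\ell$ along the
walk. Cancellation in $W_{n}$ produces a function that grows at this rate on one
piece of a typical trajectory, but not on the next. The new point is that each
such event, at nested scales along a single trajectory, costs one dimension
(Lemma \ref{lem:corners}). This can be viewed as a nonlinear relative of the
triangular systems in James' criterion for reflexivity \cite{J64}.

The amenable case of Theorem \ref{thm:torsion} is treated by adapting the
averaging argument of Adams and Ballmann \cite{AB98}. Since nearest point
projections may expand distances here, we use barycenters and the centralizer in
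their place.

\medskip
\textbf{Further comments:}

- Neither hypothesis on $X$ can be dropped from Theorem \ref{thm:words}. A
finitely generated non-amenable group $G$ of finite exponent has positive drift
on its Cayley graph, which is one-dimensional. By the Kuratowski embedding it
also has positive drift for an affine action on $\ell^{\infty}(G)$, which is
convex. In contrast, the zero drift result of \cite{HIJKW26} for CAT(0) spaces
holds in every dimension.

- The average over scales in Theorem \ref{thm:words} comes from the proof, which
bounds the number of bad scales in a long range of consecutive ones. We do not
know whether it can be removed.

- It is essential for our argument that no multiplicative constant appears in
(\ref{eq:convex}), so we obtain nothing for general semihyperbolic groups. Also,
the word $w$ is fixed before the limit is taken, so Theorem \ref{thm:words} does
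not produce free subgroups.

\section{Proof of Theorem \ref{thm:words}}

Fix $\sigma$ as in (\ref{eq:convex}) and an open cover of $X$ with constants
$\rho$ and $D$. The cover is used only through the following fact.

\begin{lem}\label{lem:cube}
Let $\Phi$ be a continuous map to $X$ from a product of $D$ nondegenerate compact
intervals. Then there are points $t,t'$ on opposite faces of this box with
$d(\Phi(t),\Phi(t'))\leq\rho$.
\end{lem}

\begin{proof}
Lebesgue's covering theorem \cite[Chapter IV]{HW41} says that if no member of a
finite open cover of a $D$-dimensional cube meets two opposite faces, then some
point lies in $D+1$ members. Apply it to a finite subcover of the pull-back of
our cover by $\Phi$.
\end{proof}

We measure the failure of $y$ to lie between $x$ and $z$ by the \emph{excess}
\[
e(x,y,z)=d(x,y)+d(y,z)-d(x,z)\geq0.
\]
As a function of $y$ it is $2$-Lipschitz and vanishes at $x$ and at $z$. By
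(\ref{eq:convex}) it satisfies
\begin{equation}\label{eq:econvex}
e(x,\sigma(y,y',t),z)\leq(1-t)e(x,y,z)+t\,e(x,y',z).
\end{equation}
Expanding both sides shows that for any four points
\begin{equation}\label{eq:four}
e(z,x,q)+e(x,y,q)=e(z,x,y)+e(z,y,q).
\end{equation}

Given $\theta,a>0$, we say that a triple $(x,p,q)$ has a
\emph{$(\theta,a)$-corner} if there is a point $z\in X$ with
\[
e(z,p,q)\geq a\qquad\text{and}\qquad e(z,x,p)\leq\theta\,e(z,p,q).
\]
So $d(z,\cdot)$ falls short of maximal growth by at least $a$ on the way from $p$
to $q$, and by much less on the way from $x$ to $p$. This property does not
involve $\sigma$ and is invariant under all isometries. A corner can occur even
when $e(x,p,q)=0$: in the $\ell^{1}$-plane take $x=(0,0)$, $p=(1,0)$, $q=(1,1)$
and $z=(0,1)$. However, only boundedly many corners can be nested along a nearly
geodesic sequence.

\begin{lem}\label{lem:corners}
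Let $\theta_{1},\dots,\theta_{J}\in(0,1/4]$ and
$\alpha_{1},\dots,\alpha_{J}\in(0,1]$ satisfy
$\theta_{j+1}\leq\theta_{j}\alpha_{j}/64$ for $j<J$. Put
$\eta=\theta_{J}\alpha_{J}/2$ and let $R>\rho/\eta$. Suppose that
$q_{0},\dots,q_{J}\in X$ satisfy
\begin{equation}\label{eq:straight}
d(o,q_{j})\leq R\quad\text{and}\quad e(o,q_{i},q_{j})\leq\eta R
\qquad(0\leq i\leq j\leq J).
\end{equation}
Then there are fewer than $D$ indices $j\in\{1,\dots,J\}$ for which
$(o,q_{j-1},q_{j})$ has a $(\theta_{j},\alpha_{j}R)$-corner.
\end{lem}

\begin{proof}
Note that $2\eta\leq\theta_{j}\alpha_{j}$ for all $j$. Suppose that $A$ is a set
of $D$ such indices. Let $Q$ be the $D$-dimensional box of all
$t=(t_{1},\dots,t_{J})$ with $0\leq t_{j}\leq4\theta_{j}$ for $j\in A$ and
$t_{j}=0$ for $j\notin A$. Define continuous maps $\Phi_{j}:Q\to X$ by
\[
\Phi_{0}(t)=o,\qquad\Phi_{j}(t)=\sigma(\Phi_{j-1}(t),q_{j},t_{j}).
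\]
By (\ref{eq:convex}) they take values in the closed ball of radius $R$ about $o$.
We will show that $\Phi_{J}$ contradicts Lemma \ref{lem:cube}.

Fix $j\in A$ and let $z$ be a point witnessing the corner. Put
\[
\psi(y)=e(z,y,q_{j}),\qquad b=\psi(q_{j-1}),\qquad c=\psi(o),
\]
so that $b\geq\alpha_{j}R$ and $e(z,o,q_{j-1})\leq\theta_{j}b$. By
(\ref{eq:four}), for every $y\in X$,
\begin{equation}\label{eq:psi}
\psi(y)=c+e(o,y,q_{j})-e(z,o,y).
\end{equation}
Taking $y=q_{j-1}$ gives $b\leq c+\eta R$.

Now let $y=\Phi_{j-1}(t)$ for some $t\in Q$. This point is obtained from
$o,q_{1},\dots,q_{j-1}$ by repeated use of $\sigma$. Hence (\ref{eq:econvex}) and
(\ref{eq:straight}) give
\[
e(o,y,q_{j-1})\leq\eta R\qquad\text{and}\qquad e(o,y,q_{j})\leq\eta R.
\]
Using (\ref{eq:four}) with $q=q_{j-1}$ we also get
\[
e(z,o,y)\leq e(z,o,q_{j-1})+e(o,y,q_{j-1})\leq\theta_{j}b+\eta R.
\]
So by (\ref{eq:psi}) the function $\psi$ is nearly constant on the image of
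$\Phi_{j-1}$:
\[
c-\theta_{j}b-\eta R\leq\psi(\Phi_{j-1}(t))\leq c+\eta R\qquad(t\in Q).
\]

Take $t,t'\in Q$ with $t_{j}=0$ and $t'_{j}=4\theta_{j}$. Then
$\Phi_{j}(t)=\Phi_{j-1}(t)$. On the other hand, (\ref{eq:econvex}) and
$\psi(q_{j})=0$ give
\[
\psi(\Phi_{j}(t'))\leq(1-4\theta_{j})(c+\eta R)\leq c+\eta R-4\theta_{j}b.
\]
Therefore
\[
\psi(\Phi_{j}(t))-\psi(\Phi_{j}(t'))\geq3\theta_{j}b-2\eta R
\geq2\theta_{j}\alpha_{j}R,
\]
and $d(\Phi_{j}(t),\Phi_{j}(t'))\geq\theta_{j}\alpha_{j}R$ because $\psi$ is
$2$-Lipschitz.

The remaining steps are too short to close this gap. Indeed, (\ref{eq:convex})
gives $d(x,\sigma(x,q,s))\leq s\,d(x,q)$, so if $j<J$ then everywhere on $Q$
\[
d(\Phi_{j},\Phi_{J})\leq\sum_{i>j}4\theta_{i}\cdot2R\leq16\,\theta_{j+1}R
\leq\tfrac{1}{4}\theta_{j}\alpha_{j}R.
\]
In all cases we obtain
$d(\Phi_{J}(t),\Phi_{J}(t'))\geq\theta_{j}\alpha_{j}R/2\geq\eta R>\rho$. This
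holds for every pair of opposite faces of $Q$, contrary to Lemma \ref{lem:cube}.
\end{proof}

Next we show that a broken path which is not geodesic has a corner.

\begin{lem}\label{lem:path}
Let $0<\theta\leq1$, let $y_{0},\dots,y_{L}\in X$, and suppose that
\[
\Delta:=\sum_{i=0}^{L-1}d(y_{i},y_{i+1})-d(y_{0},y_{L})>0.
\]
Then for some $i$ with $1\leq i\leq L-1$ the triple $(y_{i-1},y_{i},y_{i+1})$ has
a $(\theta,\theta^{L}\Delta/L)$-corner.
\end{lem}

\begin{proof}
Put $b_{i}=e(y_{0},y_{i},y_{i+1})$ for $0\leq i<L$. Then $b_{0}=0$ and
$\sum b_{i}=\Delta$. Choose $i$ maximizing $\theta^{i}b_{i}$. The maximum is at
least $\theta^{L}\Delta/L$, so $i\geq1$ and $b_{i}\geq\theta^{L}\Delta/L$.
Maximality also gives $b_{i-1}\leq\theta b_{i}$. Thus $z=y_{0}$ witnesses the
corner.
\end{proof}

We turn to the random walk. Let $L=2|w|$ and $m\geq1$. For $1\leq a\leq r$ write
$Z_{2m}^{a}=u_{a}v_{a}$, where $u_{a}$ is the product of the first $m$ increments
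and $v_{a}$ that of the next $m$. These $2r$ variables are independent with
distribution $\mu^{*m}$. Substituting them in $w$ we get
\[
W_{2m}=g_{1}g_{2}\cdots g_{L},
\]
where each $g_{i}$ is one of the variables or its inverse. As $w$ is reduced,
$g_{i}$ and $g_{i+1}$ come from different variables. As $\mu$ is symmetric, it
follows that each pair $(g_{i},g_{i+1})$ has distribution
$\mu^{*m}\otimes\mu^{*m}$.

Put $y_{i}=g_{1}\cdots g_{i}o$. The triple $(y_{i-1},y_{i},y_{i+1})$ is the image
under an isometry of $(o,g_{i}o,g_{i}g_{i+1}o)$, which is distributed as
$(o,Z_{m}o,Z_{2m}o)$. Let
\[
\Delta_{m}=\sum_{i=1}^{L}d(o,g_{i}o)-d(o,W_{2m}o)\geq0.
\]
By Lemma \ref{lem:path}, for all $\epsilon>0$ and $0<\theta\leq1$,
\begin{equation}\label{eq:union}
\mathbb{P}(\Delta_{m}\geq\epsilon m)\leq
L\,\mathbb{P}\bigl((o,Z_{m}o,Z_{2m}o)\text{ has a }
(\theta,\theta^{L}\epsilon m/L)\text{-corner}\bigr).
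\end{equation}
The right hand side refers to a single random walk, so we can now compare
different scales.

Fix $\epsilon\in(0,1)$ and $J\geq1$, and define recursively
\[
\theta_{1}=\frac{1}{4},\qquad
\alpha_{j}=\frac{\epsilon\,\theta_{j}^{L}}{L(\ell+1)2^{J}},\qquad
\theta_{j+1}=\frac{\theta_{j}\alpha_{j}}{64}.
\]
Let $\eta$ be as in Lemma \ref{lem:corners}. For a large integer $k$ put
\[
R=(\ell+1)2^{k+J},\qquad q_{j}=Z_{2^{k+j}}o\quad(0\leq j\leq J).
\]
The numbers $\theta_{j}$, $\alpha_{j}$ and $\eta$ do not depend on $k$. By
Kingman's theorem and the stationarity of the increments, for $i\leq j$,
\[
2^{-k}d(o,q_{j})\to2^{j}\ell\qquad\text{and}\qquad
2^{-k}d(q_{i},q_{j})\to(2^{j}-2^{i})\ell
\]
in probability as $k\to\infty$. Hence (\ref{eq:straight}) holds with probability
tending to $1$.

Let $\pi_{j}$ be the probability that $(o,q_{j-1},q_{j})$ has a
$(\theta_{j},\alpha_{j}R)$-corner. Taking expectations in Lemma
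\ref{lem:corners} gives $\sum_{j=1}^{J}\pi_{j}\leq D+o(1)$ as $k\to\infty$. For
$m=2^{k+j-1}$ with $1\leq j\leq J$ we have
$\theta_{j}^{L}\epsilon m/L\geq\alpha_{j}R$, so (\ref{eq:union}) with
$\theta=\theta_{j}$ gives $\mathbb{P}(\Delta_{m}\geq\epsilon m)\leq L\pi_{j}$.
Writing $p_{k}=\mathbb{P}(\Delta_{2^{k}}\geq\epsilon2^{k})$, we have proved that
\[
\limsup_{k\to\infty}\,(p_{k}+p_{k+1}+\dots+p_{k+J-1})\leq LD.
\]
So the Ces\`aro means of $(p_{k})$ have upper limit at most $LD/J$. Since $J$ is
arbitrary, they tend to $0$.

Finally let $\xi_{m}=\sum_{i=1}^{L}|d(o,g_{i}o)/m-\ell|$. Then
$\mathbb{E}\,\xi_{m}\to0$ by Kingman's theorem, and
$\Delta_{m}/m\leq L\ell+\xi_{m}$. For $m=2^{k}$ we therefore have
\[
2\,\mathbb{E}\left|\frac{d(o,W_{2m}o)}{2m}-|w|\,\ell\right|
\leq\mathbb{E}\,\xi_{m}+\frac{\mathbb{E}\,\Delta_{m}}{m}
\leq2\,\mathbb{E}\,\xi_{m}+\epsilon+L\ell\,p_{k}.
\]
Averaging over $k$ and then letting $\epsilon\to0$ gives the limit in Theorem
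\ref{thm:words}. If $w$ is a law of $G$, then $W_{n}o=o$ for all $n$, and so
$\ell=0$. \qed

\subsection*{Additional arguments for Corollary \ref{cor:law}}

Choose $r$ such that the open balls $B(\gamma o,r)$, $\gamma\in\Gamma$, cover
$X$. The set $S=\{\gamma:d(o,\gamma o)\leq2r+1\}$ is finite, and each point lies
in at most $|S|$ of the balls. So $X$ has finite macroscopic dimension.

By (\ref{eq:convex}), $\sigma(x,y,1/2)$ is a midpoint of $x$ and $y$. Taking
midpoints repeatedly, we can join two points at distance at most $T\geq1$ by at
most $2T$ steps of length at most $1$. Consequently every $\gamma$ with
$d(o,\gamma o)\leq T$ is a product of at most $2T$ elements of $S$. Since
$1\in S$, there are at most $|S|^{2T}$ such $\gamma$.

Suppose that a subgroup of $\Gamma$ satisfies a nontrivial law and is not
amenable. It then contains a finitely generated non-amenable subgroup $G$. Let
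$\mu$ be the uniform measure on a finite symmetric generating set of $G$. By
Kesten's theorem \cite{Ke59}, convolution by $\mu$ has norm $\kappa<1$ on
$\ell^{2}(G)$, so $\mu^{*n}(g)\leq\kappa^{n}$ for all $g$. For small $\epsilon>0$
and large $n$ this gives
\[
\mathbb{P}\bigl(d(o,Z_{n}o)\leq\epsilon n\bigr)\leq|S|^{2\epsilon n}\kappa^{n}
\longrightarrow0.
\]
Hence $\ell>0$, contrary to Theorem \ref{thm:words}. \qed

\section{Proof of Theorem \ref{thm:torsion}}

Let $\Gamma$ act geometrically on $X$ and preserve a conical bicombing. As we
just saw, $X$ has finite macroscopic dimension. We keep the constants $\rho$ and
$D$.

We use the barycenter of Es-Sahib and Heinich \cite{EH99} and Navas \cite{N13},
in the form given for bicombings in \cite[\S2]{De16}, see also
\cite[\S3]{Ba18}. On a complete metric space with a $\Gamma$-equivariant conical
bicombing there is a map $\beta$ from the finitely supported probability measures
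on $X$ to $X$ such that
\[
\beta(\delta_{x})=x,\qquad
d(\beta(m),\beta(m'))\leq\mathcal{W}(m,m'),\qquad
\beta(\gamma_{*}m)=\gamma\beta(m)\quad(\gamma\in\Gamma),
\]
where $\mathcal{W}$ is the $1$-Wasserstein distance. We write
$[x,y]_{t}=\beta((1-t)\delta_{x}+t\delta_{y})$. This point is at distance
$t\,d(x,y)$ from $x$ and $(1-t)d(x,y)$ from $y$.

In this section a subset $C$ of $X$ is called \emph{convex} if it is nonempty,
closed, and contains $\beta(m)$ for every $m$ supported in $C$. A continuous
function $f$ on $C$ is \emph{convex} if $f(\beta(m))\leq\int f\,dm$ for all such
$m$, and \emph{affine} if equality always holds. Nonempty sublevel sets of convex
functions are convex. The displacement $y\mapsto d(y,\gamma y)$ is convex, as one
sees by comparing $m$ with $\gamma_{*}m$. The distance to a convex set $E$ is
convex, as one sees by moving each atom of $m$ to a nearest point of $E$.

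The following remark will be used twice. Let $C$ be a convex set containing $o$,
and let $E_{n}\subset C$ be convex sets with $d(o,E_{n})\to\infty$. A subsequence
of the functions $d(\cdot,E_{n})-d(o,E_{n})$ converges locally uniformly on $C$.
Any limit $u$ is convex and $1$-Lipschitz, vanishes at $o$, and has the property
that
\begin{equation}\label{eq:slope}
\text{for every }T>0\text{ there is }q_{T}\in C\text{ with }
d(o,q_{T})=T\text{ and }u(q_{T})=-T.
\end{equation}
Indeed, take an accumulation point of $[o,x_{n}]_{T/d(o,x_{n})}$ along the
subsequence, where $x_{n}$ is a point of $E_{n}$ nearest to $o$.

A finite subgroup of $\Gamma$ fixes the barycenter of an orbit. Since the action
is geometric, the orders of finite subgroups are therefore bounded. This has two
consequences. First, locally finite subgroups of $\Gamma$ are finite, so it is
enough to consider a finitely generated torsion subgroup $H$. Second, $H$
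satisfies a law $x^{N}=1$, so it is amenable by Corollary \ref{cor:law}. We
assume that $H$ is infinite and derive a contradiction.

Let $S$ be a finite generating set of $H$, let $Z$ be the centralizer of $H$ in
$\Gamma$, and put
\[
d_{S}(y)=\max_{s\in S}d(y,sy).
\]
This function is convex and $Z$-invariant. As in the CAT(0) case \cite{R01},
\begin{equation}\label{eq:cocompact}
\text{each set }\{d_{S}\leq a\}\text{ lies within bounded distance of the orbit }Zo.
\end{equation}
To see this, choose $r$ such that every $y$ is within $r$ of some $\gamma o$. If
$d_{S}(y)\leq a$, then each $\gamma^{-1}s\gamma$ moves $o$ by at most $a+2r$. So
the tuple $(\gamma^{-1}s\gamma)_{s\in S}$ takes only finitely many values, and it
determines the coset $Z\gamma$.

\subsection*{A minimal convex set}

We claim that there is a minimal convex set invariant under the group $HZ$. By
Zorn's lemma it suffices to show that a chain of invariant convex sets has
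nonempty intersection. Suppose that it does not. Since balls are compact, the
chain contains sets $E_{n}$ with $d(o,E_{n})\to\infty$. The remark above, with
$C=X$, gives an $HZ$-invariant convex function $u$ satisfying (\ref{eq:slope}).

Let $R>0$. As $H$ is amenable, it carries a finitely supported probability
measure $\lambda$ with $\|s\lambda-\lambda\|_{1}\leq1/(2R)$ for all $s\in S$.
Choose $T\geq R$ such that $d(o,ho)\leq T$ for all $h$ in the supports of
$\lambda$ and of the $s\lambda$. With $t=R/T$ put
\[
y=\beta\Bigl((1-t)\delta_{o}+t\sum_{h}\lambda(h)\delta_{hq_{T}}\Bigr).
\]
Convexity and invariance of $u$ give $u(y)\leq-tT=-R$. For $h$ in the supports
just mentioned, $hq_{T}$ is within $2T$ of $o$. So for $s\in S$
\[
d(y,sy)\leq(1-t)d(o,so)+t\cdot2T\,\|s\lambda-\lambda\|_{1}\leq d_{S}(o)+1.
\]
Since $R$ is arbitrary, $u$ is unbounded on $\{d_{S}\leq d_{S}(o)+1\}$. This
contradicts (\ref{eq:cocompact}), because $u$ is Lipschitz and $Z$-invariant. The
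claim follows.

Let $C$ be a minimal $HZ$-invariant convex set, and from now on take $o\in C$. By
considering sublevel sets we see that
\begin{equation}\label{eq:minimal}
\text{every }HZ\text{-invariant convex function on }C\text{ is constant.}
\end{equation}

\subsection*{An affine function}

The group $H$ acts linearly on the continuous functions on $C$ that vanish at
$o$, by
\[
(h\cdot v)(y)=v(h^{-1}y)-v(h^{-1}o).
\]
If $h\cdot v=v$, then $v\circ h^{-1}-v$ is constant. This constant is zero
because $h$ has finite order. So a function fixed by a subgroup of $H$ is
invariant under that subgroup in the ordinary sense.

The set $E=C\cap\{d_{S}\leq d_{S}(o)\}$ is convex and $Z$-invariant, and so are
its translates $hE\subset C$ for $h\in H$. For each $R$, only finitely many
$h\in H$ satisfy $d(o,hE)\leq R$. Indeed, by (\ref{eq:cocompact}) and properness
these $h$ lie in finitely many cosets $\gamma Z$. Moreover $H\cap Z$ is an
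abelian torsion group, hence locally finite, hence finite.

Consider on $C$ the functions $f_{h}=d(\cdot,hE)-d(o,hE)$, which satisfy
$g\cdot f_{h}=f_{gh}$. Let $\mathcal{B}$ be the set of their locally uniform
limits along sequences of distinct elements of $H$. Since $H$ is infinite,
$\mathcal{B}$ is a nonempty compact metrizable $H$-space. Its elements are
convex, $1$-Lipschitz and $Z$-invariant, and they satisfy (\ref{eq:slope}).

By amenability there is an $H$-invariant probability measure $\nu$ on
$\mathcal{B}$. The function $\int u\,d\nu(u)$ is convex, $Z$-invariant and fixed
by $H$. By (\ref{eq:minimal}) it is identically zero. So for each finitely
supported probability measure $m$ on $C$, the continuous nonnegative function
\[
u\longmapsto\int u\,dm-u(\beta(m))
\]
has $\nu$-integral zero, and therefore vanishes on the support of $\nu$. We fix
an element $u$ of this support. It is an affine, $1$-Lipschitz, $Z$-invariant
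function on $C$ satisfying (\ref{eq:slope}).

\subsection*{Conclusion of the proof}

Let $V$ be the vector space of Lipschitz affine functions on $C$ that vanish at
$o$, and let $V_{0}$ be the subspace of bounded ones. Both are $H$-invariant. We
claim that $\dim V/V_{0}<D$.

Otherwise there are $1$-Lipschitz functions $v_{1},\dots,v_{D}\in V$ that are
linearly independent modulo $V_{0}$. Let
$U=(v_{1},\dots,v_{D}):C\to\mathbb{R}^{D}$. The set $U(C)-U(C)$ is symmetric and
convex in the usual sense, and no nonzero linear form is bounded on it. Hence it
is all of $\mathbb{R}^{D}$. So we can choose $a_{i},b_{i}\in C$ with
$U(b_{i})-U(a_{i})=D(\rho+1)\mathbf{e}_{i}$, where $(\mathbf{e}_{i})$ is the
standard basis. The map
\[
\Phi:[0,1]^{D}\to C,\qquad
\Phi(t)=\beta\Bigl(\frac{1}{D}\sum_{i=1}^{D}
\bigl((1-t_{i})\delta_{a_{i}}+t_{i}\delta_{b_{i}}\bigr)\Bigr),
\]
is continuous and satisfies $U(\Phi(t))=U(\Phi(0))+(\rho+1)t$. It therefore sends
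opposite faces to sets at distance at least $\rho+1$. This contradicts Lemma
\ref{lem:cube} and proves the claim.

By Burnside's theorem, a subgroup of $\mathrm{GL}_{n}(\mathbb{R})$ of finite
exponent is finite. So a subgroup $H_{0}$ of finite index in $H$ acts trivially
on $V/V_{0}$. In particular $g\cdot u-u$ is bounded for each $g\in H_{0}$.

Given $R>0$, let $x_{R}\in C$ be an accumulation point of $[o,q_{T}]_{R/T}$ as
$T\to\infty$, with $q_{T}$ as in (\ref{eq:slope}). For each fixed $g\in H_{0}$
the function $g\cdot u$ is affine and vanishes at $o$, so
\[
(g\cdot u)\bigl([o,q_{T}]_{R/T}\bigr)=\frac{R}{T}\,(g\cdot u)(q_{T})
=\frac{R}{T}\,\bigl(-T+O(1)\bigr)\longrightarrow-R.
\]
Thus $(g\cdot u)(x_{R})=-R$ for all $g\in H_{0}$ and all $R>0$.

The closed convex hull of $H_{0}\cdot u$, in the space of continuous functions on
$C$ with locally uniform convergence, is compact by the Arzel\`a--Ascoli theorem.
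It consists of affine $Z$-invariant functions taking the value $-R$ at $x_{R}$
for every $R$. As $H_{0}$ is amenable, it fixes one of them, say $\bar{u}$. Then
$\bar{u}$ is $H_{0}$-invariant, so
\[
y\longmapsto\max_{h\in H}|\bar{u}(hy)|
\]
is a maximum of finitely many convex functions on $C$. It is convex,
$HZ$-invariant and unbounded, which contradicts (\ref{eq:minimal}). Hence $H$ is
finite, and Theorem \ref{thm:torsion} is proved. \qed

\begin{thebibliography}{CCGHO25}

\bibitem[AB98]{AB98} S. Adams and W. Ballmann, Amenable isometry groups of
Hadamard spaces, \emph{Math. Ann.} 312 (1998).

\bibitem[Ad82]{Ad82} S. I. Adian, Random walks on free periodic groups,
\emph{Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982).

\bibitem[Ba18]{Ba18} G. Basso, Fixed point theorems for metric spaces with a
conical geodesic bicombing, \emph{Ergodic Theory Dynam. Systems} 38 (2018).

\bibitem[CCGHO25]{CCGHO25} J. Chalopin, V. Chepoi, A. Genevois, H. Hirai and
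D. Osajda, Helly groups, \emph{Geom. Topol.} 29 (2025).

\bibitem[De16]{De16} D. Descombes, Asymptotic rank of spaces with bicombings,
\emph{Math. Z.} 284 (2016).

\bibitem[DL15]{DL15} D. Descombes and U. Lang, Convex geodesic bicombings and
hyperbolicity, \emph{Geom. Dedicata} 177 (2015).

\bibitem[DL16]{DL16} D. Descombes and U. Lang, Flats in spaces with convex
geodesic bicombings, \emph{Anal. Geom. Metr. Spaces} 4 (2016).

\bibitem[EH99]{EH99} A. Es-Sahib and H. Heinich, Barycentre canonique pour un
espace m\'etrique \`a courbure n\'egative, \emph{S\'eminaire de Probabilit\'es}
33 (1999).

\bibitem[Ha22]{Ha22} T. Haettel, A link condition for simplicial complexes, and
CUB spaces, preprint, 2022.

\bibitem[HO21]{HO21} T. Haettel and D. Osajda, Locally elliptic actions, torsion
groups, and nonpositively curved spaces, arXiv:2110.12431.

\bibitem[HIJKW26]{HIJKW26} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu,
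Torsion subgroups and fixed-point rigidity in CAT(0) geometry, arXiv:2603.26158.

\bibitem[HW41]{HW41} W. Hurewicz and H. Wallman, \emph{Dimension Theory},
Princeton University Press, 1941.

\bibitem[J64]{J64} R. C. James, Weak compactness and reflexivity, \emph{Israel J.
Math.} 2 (1964).

\bibitem[KL06]{KL06} A. Karlsson and F. Ledrappier, On laws of large numbers for
random walks, \emph{Ann. Probab.} 34 (2006).

\bibitem[KM99]{KM99} A. Karlsson and G. A. Margulis, A multiplicative ergodic
theorem and nonpositively curved spaces, \emph{Comm. Math. Phys.} 208 (1999).

\bibitem[Ke59]{Ke59} H. Kesten, Full Banach mean values on countable groups,
\emph{Math. Scand.} 7 (1959).

\bibitem[Ki68]{Ki68} J. F. C. Kingman, The ergodic theory of subadditive
stochastic processes, \emph{J. Roy. Statist. Soc. Ser. B} 30 (1968).

\bibitem[L13]{L13} U. Lang, Injective hulls of certain discrete metric spaces and
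groups, \emph{J. Topol. Anal.} 5 (2013).

\bibitem[N13]{N13} A. Navas, An $L^{1}$ ergodic theorem with values in a
non-positively curved space via a canonical barycenter map, \emph{Ergodic Theory
Dynam. Systems} 33 (2013).

\bibitem[R01]{R01} K. Ruane, Dynamics of the action of a CAT(0) group on the
boundary, \emph{Geom. Dedicata} 84 (2001).

\bibitem[S26]{S26} J. Schillewaert, A local-to-global fixed point theorem for
CAT(0) spaces with a uniform elliptic gap, arXiv:2610.41468.

\bibitem[Sw99]{Sw99} E. Swenson, A cut point theorem for CAT(0) groups,
\emph{J. Differential Geom.} 53 (1999).

\bibitem[T70]{T70} W. Takahashi, A convexity in metric space and nonexpansive
mappings, I, \emph{K\=odai Math. Sem. Rep.} 22 (1970).

\end{thebibliography}

\end{document}
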